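\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\PP}{\mathbf P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\q}{\mathfrak q}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\prim}{\mathrm{prim}}

\title{Fano manifolds for all polarized deformations of Hilb$^n$ K3}
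\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the primitive second cohomology of every polarized hyper-K\"ahler manifold of K3$^{[n]}$-type is, up to a Tate twist, a rational sub-Hodge structure of the fourth cohomology of a smooth Fano variety. In particular, we attach a family of Fano manifolds to the fourfolds of K3$^{[2]}$-type of every degree and divisibility. The Fano manifolds are deformations of moduli spaces of skew-Hermitian bundles on a double cover of $\PP^2$.
\end{abstract}

\section*{Introduction}

A moduli space of sheaves on a surface often has more deformations than the surface. For the projective plane, the deformations of the Hilbert scheme were constructed by Nevins and Stafford \cite{NS}. Li and Zhao \cite{LZ} studied their birational geometry and the positivity of their anticanonical class. The cohomology of these varieties is algebraic, so it carries no periods. For a K3 surface the situation is reversed. The deformations are hyper-K\"ahler manifolds, with trivial canonical class, and the polarized ones depend on $20$ periods.

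A few well-known Fano manifolds have both features. The fourth cohomology of a cubic fourfold contains the primitive second cohomology of a hyper-K\"ahler fourfold of square $6$ \cite{BD}. There are similar relations between Gushel--Mukai fourfolds and square $2$ \cite{DK}, and between hyperplane sections of Gr$(3,10)$ and square $22$ \cite{DV}. These examples raise two questions:
\begin{enumerate}
\item Do the periods of every polarized hyper-K\"ahler manifold of K3$^{[n]}$-type come from a Fano manifold?
\item Is there one construction which works in every degree?
\end{enumerate}

Most earlier work starts from the Fano side; see \cite{FM}. Bridgeland stability produces infinitely many families of hyper-K\"ahler manifolds from cubic and Gushel--Mukai fourfolds \cite{BLMNPS,PPZ}, but their primitive lattices have discriminant $3$ or $4$. The closest result to ours is due to Flapan, Macr\`i, O'Grady and Sacc\`a \cite{FMOS}. For a polarization of square $2$ and divisibility $2$, they show that a fixed component of the associated involution is a Fano manifold of index $3$. The discriminants in their series are congruent to $3$ modulo $4$, and the relation between the Hodge structures is stated there as an expectation. Zuliani \cite{Zu} computes the Hodge numbers of the eightfold in that series and discusses the link with hyper-K\"ahler fourfolds.

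We answer both questions positively at the level of Hodge structures.

\begin{theorem}[Theorem \ref{thm:all}]\label{intro:all}
Let $Y$ be a polarized hyper-K\"ahler manifold deformation equivalent to a Hilbert scheme of points on a K3 surface. Then there are a smooth Fano variety $X$ and an injective morphism of Hodge structures
\[H^2(Y,\QQ)_{\prim}(-1)\hookrightarrow H^4(X,\QQ).\]
If the positive integer $d$ represents the discriminant of $H^2(Y,\QQ)_{\prim}$ modulo squares, one may take $X$ of dimension $d+3$ with $K_X$ divisible by $2$.
\end{theorem}

For fourfolds the construction matches the integral periods. Recall that a polarization of square $2d$ on a fourfold of K3$^{[2]}$-type has divisibility $1$ or $2$, and that the second case requires $d\equiv3\pmod 4$. The following table therefore covers every moduli space.
\begin{equation}\label{table}
\begin{array}{c|c|c|c}
\text{divisibility}&d&e&n\\ \hline
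1&d\geq1&1&d+3\\
2&d\equiv3\ (\mathrm{mod}\ 4),\ d\geq7&2&(d+9)/4\\
2&d\equiv3\ (\mathrm{mod}\ 8)&0&(d+13)/4
\end{array}
\end{equation}

\begin{theorem}[Theorem \ref{thm:four}]\label{intro:four}
Let $Y$ be a general polarized fourfold of K3$^{[2]}$-type of square $2d$. Take $e,n$ from \eqref{table} and put $N=n+e(e+3)/2$. Then there are a polarized manifold $M$ of K3$^{[N]}$-type and a Fano submanifold $X\subset M$ such that:
\begin{enumerate}
\item $\dim X=n$ and $-K_X=(3-e)H$ for an ample line bundle $H$;
\item there is a Hodge isometry $H^2(Y,\ZZ)_{\prim}\simeq H^2(M,\ZZ)_{\prim}$;
\item $H^2(M,\QQ)_{\prim}(-1)$ is a sub-Hodge structure of $H^4(X,\QQ)$.
\end{enumerate}
\end{theorem}

The construction is as follows. Let $S\to\PP^2$ be a K3 double plane with involution $\iota$. We consider stable bundles $E$ of large odd rank with a skew-Hermitian form $E\to\iota^*E^\vee(e+3)$. Such a form degenerates on the ramification curve and over a plane curve of degree $e$. The pairs with a fixed general cokernel form a smooth projective variety with $-K=(3-e)H$ (Section \ref{sec:herm}). The main difficulty is to show that this variety is non-empty and that it sees the periods of $S$. We prove both by finding a closed formula for certain Chern classes on Hilb$^N S$ (Section \ref{sec:hilb}). Finally, the variety survives in all $20$ polarized deformations of the moduli space of bundles, although the surface does not (Section \ref{sec:def}).

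Several ideas have precedents. The double plane is also the main tool of \cite{FMOS}, where it appears in a degeneration. Mukai \cite{Mu} realized Fano threefolds as Brill--Noether loci of bundles. Our Chern class formula is an analogue, for a surface with an involution, of the formula of Carlsson and Okounkov \cite{CO}, and its proof uses Negu\c t's residue method \cite{Ne,Ne2}. The deformation step is a variant of Voisin's theorem on Lagrangian submanifolds \cite{Vo}; see also \cite{LP}.

We do not determine the Picard number of $X$ or the rest of its cohomology, and we make no claim about derived categories. We work over $\CC$.

\section{Background Material}

\subsection{Review: moduli of sheaves on a K3 surface}

Let $S$ be a projective K3 surface with holomorphic $2$-form $\sigma$. Let $\Lambda=H^*(S,\ZZ)$ carry the Mukai pairing
\[((r,c,s),(r',c',s'))=cc'-rs'-r's,\]
and put $(r,c,s)^\vee=(r,-c,s)$. We write $\langle x,x'\rangle=\int_Sxx'$, and $T\subset H^2(S,\CC)$ for the complexified transcendental lattice. For a perfect complex $\cE$ on $S\times V$, with $V$ smooth and projective, write
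\[\ch(\cE)\sqrt{\mathrm{td}_S}=\sum_jv_j(\cE),\qquad v_j(\cE)\in\Lambda\otimes H^{2j}(V,\QQ).\]

Let $h$ be ample. Let $v=(r,c,s)$ be algebraic with $r>0$, $\gcd(r,c\cdot h)=1$ and $v^2=2N-2\geq2$. We use the following facts \cite{HL,OG,Yo}.
\begin{itemize}
\item The moduli space $M$ of slope stable sheaves of class $v$ is a projective manifold of K3$^{[N]}$-type, with a universal sheaf $\cE$.
\item The map $\theta:v^\perp\to H^2(M,\ZZ)$, $\theta(x)=(v_1(\cE),x)$, is a Hodge isometry.
\item The symplectic form $\omega$ of $M$ is a constant multiple of $\int_S\sigma\wedge\mathrm{tr}(\tau\circ\tau')$, for $\tau,\tau'\in\mathrm{Ext}^1(E,E)$. We fix the constant by $[\omega]=\theta(\sigma)$ and use the same formula for all sheaves on $S$.
\item The Donaldson class $\big(c_2(\cE)-\frac{r-1}{2r}c_1(\cE)^2\big)/h$ is nef.
\end{itemize}
The class
\[u(\cE)=\sum_ju_j(\cE)=\exp\big(-(v_1(\cE),v)/v^2\big)\sum_jv_j(\cE)\]
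does not change when $\cE$ is twisted by a line bundle on $M$.

\begin{theorem}[Markman \cite{Ma}; see Theorem 2.4 in \cite{Ob}]\label{thm:markman}
Let $M,M'$ be two such moduli spaces, with Mukai vectors $v,v'$ and universal sheaves $\cE,\cE'$. For every isometry $g$ of $\Lambda\otimes\CC$ with $g(v)=v'$, there is a unique isometric graded ring isomorphism $\gamma(g):H^*(M,\CC)\to H^*(M',\CC)$ with $(g\otimes\gamma(g))u(\cE)=u(\cE')$.
\end{theorem}

Identify $v^\perp$ with $H^2(M,\ZZ)$ and define
\[\alpha:H^2(M,\QQ)\to H^4(M,\QQ),\qquad\alpha(x)=(u_2(\cE),x).\]

\begin{lemma}\label{lem:hodge}
The parallel transport of $\alpha$ to any K\"ahler deformation of $M$ is a morphism of Hodge structures of type $(1,1)$.
\end{lemma}
\begin{proof}
By Theorem \ref{thm:markman}, $\alpha$ is equivariant for the action $\gamma$ of $\mathrm{SO}(v^\perp\otimes\CC)$. The derivative of this action is the Looijenga--Lunts--Verbitsky action of $\mathfrak{so}(H^2(M,\CC))$, by Lemma 4.13 in \cite{Ma}. For each deformation, the operator which acts by $p-q$ on $H^{p,q}$ belongs to this Lie algebra \cite{LL}. Hence it commutes with $\alpha$.
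\end{proof}

\subsection{Review: Nakajima operators}

We follow the conventions of \cite{Le,MN}. The operators $\q_a(x)$, for $a\in\ZZ$ and $x\in H^*(S)$, act on $\bigoplus_NH^*(S^{[N]},\CC)$. They satisfy $\q_0=0$ and
\[[\q_a(x),\q_{a'}(x')]=a\,\delta_{a+a',0}\langle x,x'\rangle.\]
This space is the polynomial ring in the $\q_a(x)$, where $a>0$ and $x$ runs over a basis. We give $\q_a(x)$ weight $a$. Let $\q'_a(x)=[c_1(\cO^{[\bullet]}),\q_a(x)]$. Since $K_S=0$, Lehn's theorem reads
\begin{equation}\label{eq:lehn}
[\q'_a(x),\q_{a'}(x')]=-aa'\,\q_{a+a'}(xx').
\end{equation}

Let $\mathcal Z\subset S\times S^{[N]}$ be the universal subscheme, with ideal $\cI$. Let $G_j(x)$ be the cup product with $\pr_*(\ch_j(\cO_{\mathcal Z})\,x)$. For $x\in H^2(S)$, Theorem 1.6 in \cite{MN} gives
\begin{equation}\label{eq:G}
G_2(x)=-\sum_{a}\q_a(x)\q_{-a}(\pt),\qquad
G_3(x)=-\frac12\sum_{a+i+j=0}\q_a(x)\q_i(\pt)\q_j(\pt).
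\end{equation}
The factors in each term commute.

The nested Hilbert scheme $S^{[N,N+1]}$ parameterizes pairs $I'\subset I$ with $I/I'$ of length one. It has maps $\rho_-$ to $S\times S^{[N]}$ and $\rho_+$ to $S\times S^{[N+1]}$. Let $\cL$ be the line bundle with fibre $I/I'$, and let $\xi=c_1(\cL)$. As a correspondence, $S^{[N,N+1]}$ defines $\q_1$ in one direction and $-\q_{-1}$ in the other. The class $\xi$ defines $\q_1'$ and $\q'_{-1}$.

For a K-theory class $F$, put $c_z(F)=\sum_ic_i(F)z^{\operatorname{rk}F-i}$. For a function $f(z)$ regular at $z=0$, we have
\begin{equation}\label{eq:push}
\rho_{-*}f(\xi)=-\Res_{z=0}\frac{f(z)}{c_{-z}(\cI)},\qquad
\rho_{+*}f(\xi)=\Res_{z=0}f(-z)\,c_z(\cI).
\end{equation}
Indeed, let $0\to F_1\to F_0\to\cI\to0$ be a locally free resolution on the target. For $\rho_-$, the nested scheme is the zero scheme of a regular section of $F_1^\vee\otimes\cL$ on the bundle of rank one quotients $\cL$ of $F_0$. For $\rho_+$, it is the zero scheme of a regular section of $F_0\otimes\cL^{-1}$ on the bundle of lines $\cL\subset F_1$. See Section 2 in \cite{Ne}. Now apply the projective bundle formula.

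\section{Skew-Hermitian Bundles}\label{sec:herm}

\subsection{The space of forms}

Fix integers $e\geq0$ and $n\geq1$, and put
\[k=e+3,\qquad m=\frac{e(e+3)}2=\dim|\cO_{\PP^2}(e)|,\qquad N=n+m.\]
Assume $N\geq2$. Choose a prime $r>\max(N,k)$ and an integer $b>1$ with
\[b\equiv k^2(r-1)^2/4-N+1\pmod r.\]
Let $S$ be a K3 surface with $\Pic S=\ZZ h\oplus\ZZ\ell$, where $h^2=2$, $h\ell=0$, $\ell^2=-2b$ and $h$ is nef. No $(-2)$-class is orthogonal to $h$, and $h$ has even degree on every curve. So $|h|$ defines a double cover $\pi:S\to\PP^2$ branched along a smooth sextic; see \cite{HuK3}. Let $\iota$ be the involution and $C\in|3h|$ its fixed curve. Then $\iota^*=-1$ on $h^\perp\subset H^2(S)$.

Let $L=\pi^*\cO(k)$, with its natural linearization, and define
\[\Phi E=\iota^*E^\vee\otimes L,\qquad w=(0,h,k).\]
On $\Lambda$ the functor $\Phi$ acts as the reflection $R(x)=x-(x,w)w$. In families, $v_j(\Phi\cE)=(-1)^jRv_j(\cE)$. By the choice of $b$, there is an integer $s$ such that $v=(r,\frac{k(r-1)}2h+\ell,s)$ satisfies
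\begin{equation}\label{eq:gram}
v^2=2N-2,\qquad(v,w)=-k,\qquad w^2=2.
\end{equation}
The degree $k(r-1)$ of $v$ is prime to $r$. Let $M$ be the moduli space of class $v$. Every $E\in M$ is locally free: otherwise the stable sheaf $E^{\vee\vee}$ would have a Mukai vector of square at most $2N-2-2r<-2$.

\begin{lemma}\label{lem:inj}
If $b\gg0$, then for every $E\in M$ every non-zero map $E\to\Phi E$ is injective.
\end{lemma}
\begin{proof}
Suppose that the image has rank strictly between $0$ and $r$. The bundles $E$ and $\Phi E$ are stable of slopes $k-k/r$ and $k+k/r$. The Harder--Narasimhan slopes of the image lie between these numbers. Those of the kernel are at most $k-k/r$, and the degree of the kernel is bounded below. So $E$ has a filtration by torsion-free slope stable sheaves of classes $x_i=(r_i,c_i,s_i)$, with $r_i<r$ and slopes bounded independently of $b$. With $c=c_1(E)$,
\[\frac{v^2}r=\sum_i\frac{x_i^2}{r_i}-\sum_ir_i\Big(\frac{c_i}{r_i}-\frac cr\Big)^2.\]
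Here $x_i^2\geq-2$, and the coefficient of $h$ in $c_i/r_i-c/r$ is bounded. The coefficient of $\ell$ has the form $j/r_i-1/r$ with $j\in\ZZ$, so its absolute value is at least $1/r^2$. The right side therefore tends to infinity with $b$, while the left side is fixed.
\end{proof}

We fix such a $b$ from now on.

\begin{definition}
A skew-Hermitian form on $E$ is a map $\varphi:E\to\Phi E$ with $\Phi(\varphi)=-\varphi$.
\end{definition}

For a vector bundle $\cA$ on $S\times V$, let $B(\cA)=R\pr_*(\cA\otimes\iota^*\cA\otimes L)$. Applying $\iota$ and exchanging the factors gives an involution of $B(\cA)$, with eigenspaces $B^\pm(\cA)$. The skew-Hermitian forms on $E$ are the elements of $H^0(B^-(E^\vee))$.

We apply the Lefschetz--Riemann--Roch theorem \cite{BFQ}. The trace of the exchange on $\cA\otimes\cA$ is the Adams operation $\psi^2\cA$. Also $\mathrm{td}(C)/(1+\exp(-C))=1/2$ on $C$, since $K_C=C|_C$. Hence
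\begin{equation}\label{eq:B}
\ch B^\pm(\cA)=\tfrac12\ch B(\cA)\pm\tfrac14\pr_*\big(C\exp(kh)\ch\psi^2\cA\big).
\end{equation}
For an arbitrary K-theory class $\cA$, we take \eqref{eq:B} as the definition of the Chern character of $B^\pm(\cA)$, and thus of its rational Chern classes. In this sense
\begin{equation}\label{eq:add}
B^\pm(\cA+\cA')=B^\pm(\cA)+B^\pm(\cA')+R\pr_*(\iota^*\cA\otimes\cA'\otimes L).
\end{equation}
Writing $v_j=v_j(\cE)$, formula \eqref{eq:B} becomes
\begin{equation}\label{eq:Bv}
\ch B^-(\cE^\vee)=-\frac12\sum_{i,j}(-1)^{i+j}(v_i,Rv_j)+\frac32\sum_j(-2)^j(v_j,w).
\end{equation}

Let $\cE$ be the universal bundle on $S\times M$. By \eqref{eq:gram} and \eqref{eq:Bv}, $B^-(\cE^\vee)$ has rank $1-n$. Stability gives $\mathrm{Ext}^2(E,\Phi E)=\mathrm{Hom}(\Phi E,E)^*=0$. So $B^-(\cE^\vee)$ is represented by a complex of vector bundles $A^0\to A^1$. In the bundle of lines $\PP(A^0)$, let $Z$ be the zero scheme of the induced section of $A^1\otimes\cO(1)$. It parameterizes pairs $(E,[\varphi])$ with $\varphi\neq0$ skew-Hermitian. The fibres of $p:Z\to M$ are projective spaces, and every component of $Z$ has dimension at least $2N-n=N+m$.

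By Lemma \ref{lem:inj}, there is an exact sequence
\begin{equation}\label{eq:univ}
0\to\cE\to\Phi\cE\otimes\cO(1)\to\cK\to0
\end{equation}
on $S\times Z$ with $\cK$ flat over $Z$. The determinant of $\varphi$ is a non-zero section of $\pi^*\cO(k)$, anti-invariant because $r$ is odd. Its divisor is therefore $\Gamma_D=C+\pi^*D$, for a plane curve $D$ of degree $e$. We obtain a morphism
\[\det:Z\to|\cO_{\PP^2}(e)|.\]
It is finite on each fibre of $p$, being given there by forms of degree $r$ without common zeros.

\begin{lemma}\label{lem:dim}
Every component of $Z$ has dimension $N+m$ and dominates $|\cO_{\PP^2}(e)|$. Moreover $p_*[Z]=c_n(-B^-(\cE^\vee))$.
\end{lemma}
\begin{proof}
Let $V$ be a resolution of a component of $\det^{-1}(D)$. By \eqref{eq:univ}, $(v_1(\cK),\sigma)=-2\theta(\sigma)$ on $V$. The left side vanishes, since $\cK$ is supported on $\Gamma_D\times V$ and $\sigma$ restricts to zero on curves. So the holomorphic form $\omega$ pulls back to zero on $V$. The image of $V$ in $M$ is then isotropic, of dimension at most $N$.

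As $p$ is finite on $\det^{-1}(D)$, all fibres of $\det$ have dimension at most $N$. This proves the first statement. So $[Z]$ is the top Chern class of $A^1\otimes\cO(1)$, whose push-forward is $c_n(A^1-A^0)$.
\end{proof}

\subsection{Forms with a fixed cokernel}

Let $U\subset|\cO_{\PP^2}(e)|$ be the set of smooth curves transverse to the branch sextic; for $e=0$ it is a point. Let $Z_U=\det^{-1}(U)$. The curves $\Gamma_D$ form a family $\Gamma\to U$ of connected nodal curves. The space $\Pic(\Gamma/U)$ is smooth and separated, being an extension of the Picard spaces of the smooth components by a torus. Viewing its points as sheaves on $S$, the trace formula gives it a holomorphic $2$-form $\omega_P$. Let $P\subset\Pic(\Gamma/U)$ be the closed subspace defined by
\[K\otimes\iota^*K\simeq L^2|_{\Gamma_D}.\]

\begin{lemma}\label{lem:kappa}
The cokernel defines a proper morphism $\kappa:Z_U\to P$. The Zariski tangent spaces of $P$ have dimension at most $2m$. On every Zariski tangent space of $Z_U$,
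\[\kappa^*\omega_P=-2p^*\omega.\]
\end{lemma}
\begin{proof}
The corank of $\varphi$ at a point is at most the multiplicity of $\Gamma_D$ there. At a node, which lies on $C$, the form $\varphi$ is alternating on a space of odd dimension, so its corank is odd. Thus the corank is $1$ along all of $\Gamma_D$, and $\cK$ is a line bundle on $\Gamma\times_UZ_U$. Applying $\Phi$ to \eqref{eq:univ} gives
\[\cK\simeq\mathcal Ext^1(\iota^*\cK,L)\simeq\iota^*\cK^{-1}\otimes L^2\]
up to line bundles from $Z_U$. This defines $\kappa$, which is proper because $Z_U$ is proper over $U$.

A tangent space to a fibre of $P\to U$ is the anti-invariant part of $H^1(\cO_{\Gamma_D})$. The anti-invariant part of $\pi_*\cO_{\Gamma_D}$ is $\cO_D(-3)$, and $h^1(\cO_D(-3))=h^0(\cO_D(e))=m$. Since $\dim U=m$, the bound follows.

Finally, compute the trace pairing for $K$ on its resolution $E\to\Phi E$. It is the pairing for $\Phi E$ minus the pairing for $E$. Dualizing preserves the trace pairing, while $\iota^*=-1$ on $H^2(\cO_S)$. So the pairing for $\Phi E$ is the negative of that for $E$.
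\end{proof}

\begin{lemma}\label{lem:smooth}
Let $z\in Z_U$ be the only point of its fibre over $M$. Then at $z$ the scheme $Z$ is smooth, $p$ is an immersion, and $d\kappa$ has rank $2m$. The fibre of $\kappa$ is smooth of dimension $n$ at $z$, with tangent space $(T_zZ)^\perp$, the orthogonal being taken for $\omega$.
\end{lemma}
\begin{proof}
The scheme-theoretic fibre of $p$ is a reduced point, so $T_zZ\subset T_{p(z)}M$. Let $j=\dim T_zZ\geq N+m$. By Lemma \ref{lem:kappa}, $\ker d\kappa$ has dimension at least $j-2m$ and lies in $(T_zZ)^\perp$, which has dimension $2N-j$. Hence $j=N+m$, and $\ker d\kappa=(T_zZ)^\perp$ has dimension $n$. The fibre has dimension at least $N+m-2m=n$ at $z$, so it is smooth there.
\end{proof}

Let $Z_i$ run over the components of $Z$ on which $p$ is generically finite, and put $P_i=\kappa(Z_i\cap Z_U)$. The fibres of $p$ are irreducible, so Lemma \ref{lem:smooth} applies at a general point of $Z_i$. It shows that $\dim P_i=2m$ and that $\omega_P$ is generically non-degenerate on $P_i$.

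\begin{definition}
A leaf is a connected component of $Z_i\cap\kappa^{-1}(K)$, for some $i$ and a general $K\in P_i$.
\end{definition}

\begin{proposition}\label{prop:leaf}
Every leaf $X$ is a smooth projective $n$-fold, embedded by $p$ in $M$. The form $\omega$ vanishes on $X$ and induces an exact sequence
\begin{equation}\label{eq:normal}
0\to\cO_X^{\oplus2m}\to N_{X/M}\to\Omega^1_X\to0.
\end{equation}
The class
\[\zeta=c_n(-B^-(\cE^\vee))\cdot\theta(\sigma)^m\theta(\bar\sigma)^m\in H^*(M,\CC)\]
is a linear combination of classes of leaves.
\end{proposition}
\begin{proof}
Let $Z'\subset Z_U$ be the closed set of points which lie on positive-dimensional fibres of $p$. We claim that $\kappa(Z')$ contains no $P_i$. Otherwise, as $\dim P\leq2m$, some component $V$ of $Z'$ maps onto $P_i$.

On a dense open subset of $V$, the differential of $\kappa:V\to P_i$ is surjective and $\omega_P$ is non-degenerate on its image. Let $F$ be the fibre of $p$ through a general point of $V$. Then $F\cap Z_U\subset V$, because $F$ is irreducible. Vectors tangent to $F$ lie in the kernel of $p^*\omega$. By Lemma \ref{lem:kappa}, they are killed by $d\kappa$ on that open subset. So $\kappa$ is constant on an open subset of $F$, and hence so is $\det$. This contradicts the finiteness of $\det$ on $F$, and proves the claim.

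Thus Lemma \ref{lem:smooth} applies at every point of $\kappa^{-1}(K)$, for $K\in P_i$ general. In particular $X$ is smooth, $p|_X$ is an injective immersion, and $T_X^\perp=T_Z|_X$. The kernel of $N_{X/M}\to\Omega_X^1$ is $T_Z|_X/T_X$, which $d\kappa$ identifies with $T_KP\otimes\cO_X$.

Let $\beta$ be a closed $2n$-form on $M$, and let $X_i$ be a general fibre of $Z_i\cap Z_U\to P_i$. Lemmas \ref{lem:dim} and \ref{lem:kappa} and integration along the fibres give
\[\int_M\zeta\,\beta=\sum_i\int_{Z_i}p^*\big((\omega\bar\omega)^m\beta\big)=\sum_i4^{-m}\int_{P_i}(\omega_P\bar\omega_P)^m\cdot\int_{X_i}\beta.\]
The integrals over $P_i$ are finite, as one sees by taking for $\beta$ a power of a K\"ahler form.
\end{proof}

\subsection{The canonical class}

\begin{proposition}\label{prop:can}
On every leaf $X$ there is an ample integral class $H$ such that, in $H^2(X,\QQ)$,
\[c_1(X)=(3-e)H,\qquad\theta(x)|_X=-(x,w)H\quad\text{for all }x\in v^\perp.\]
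In particular, $X$ is Fano if $e\leq2$.
\end{proposition}
\begin{proof}
On $S\times X$ we have $\cK\simeq K\boxtimes\mathcal N$ for a line bundle $\mathcal N$. Put $\widetilde\cE=\cE\otimes\mathcal N^{-1}$ and $\mathcal N'=\cO(1)\otimes\mathcal N^{-2}$. Then \eqref{eq:univ} becomes
\[0\to\widetilde\cE\to\Phi\widetilde\cE\otimes\mathcal N'\to K\boxtimes\cO_X\to0.\]
Applying $\Phi(-)\otimes\mathcal N'$ returns the same map up to sign, and shows that its cokernel is $K\boxtimes\mathcal N'$. So $\mathcal N'$ is trivial. It follows that $v_1(\widetilde\cE)=-Rv_1(\widetilde\cE)$. Hence
\[v_1(\widetilde\cE)=-w\otimes H\]
for some $H\in H^2(X,\QQ)$. This proves the formula for $\theta$.

The class $c_1(\widetilde\cE)$ is rationally a pull-back from $S$, and the K\"unneth component of $c_2(\widetilde\cE)$ in $H^2(S)\otimes H^2(X)$ is $h\otimes H$. As $h$ is primitive, $H$ is integral. The Donaldson class restricts to $2H$, so $H$ is nef. An ample class of $M$ restricts to a multiple of $H$, so $H$ is ample.

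Since $c_1(M)=0$ and the normal bundle of $X$ in $Z$ is trivial, adjunction in $\PP(A^0)$ gives
\[c_1(X)=c_1\big((A^0-A^1)\otimes\cO(1)\big)=c_1(B^-(\widetilde\cE^\vee)).\]
By \eqref{eq:Bv} this is $(v_1(\widetilde\cE),Rv-3w)$. As $(w,Rv)=k$, it equals $(6-k)H=(3-e)H$.
\end{proof}

\section{Non-vanishing via Hilbert Schemes}\label{sec:hilb}

We have not yet shown that a leaf exists. The goal of this section is Corollary \ref{cor:exist}, which produces a leaf on which $\alpha$ does not vanish.

\subsection{A formula for the Chern classes}

In this subsection $k$ is fixed and $N$ varies. On $S^{[N]}$ consider the class
\[W_N=B^-(\cO)-B^-(\cI).\]
It has rank $N$ and the same Chern classes as $-B^-(\cI)$. Let $t$ be a variable, and put
\[\Omega_N=c_t(W_N),\qquad\Omega=\sum_{N\geq0}\Omega_N,\qquad\nu=t+kh.\]
Let $\varepsilon_a$ be $1$ for $a$ odd and $0$ for $a$ even. Let $\{x_i\}$ and $\{x^i\}$ be dual bases of $H^*(S)$ for $\langle\,,\rangle$.

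\begin{theorem}\label{thm:gauss}
We have
\[\Omega=\exp\sum_{a\geq1}\frac1a\Big((-1)^{a-1}\q_a(\nu-\varepsilon_aC)+\frac12\sum_i\q_a(x_i)\q_a(\iota^*x^i)\Big).\]
\end{theorem}
\begin{proof}
Since $\Omega_0=1$, it is enough to show that $\Omega$ is killed by the operators
\begin{equation}\label{eq:J}
J_a(x)=\q_{-a}(x)+\q_a(\iota^*x)+(-1)^{a-1}\langle x,\nu-\varepsilon_aC\rangle,\qquad a\geq1.
\end{equation}

\textbf{Step 1: adding a point.} Let $\Delta\subset S\times S$ be the diagonal. The Lefschetz number of $\iota$ is $-18=-C^2$, so \eqref{eq:B} gives
\[\ch B^\pm(\cO_\Delta)=-\tfrac12C^2\pm C\exp(kh)=\ch\big(L-L(\mp C)\big).\]
Over $S^{[N,N+1]}$ the two universal ideals satisfy $\cI=\cI'+\cL\otimes\cO_\Delta$. By \eqref{eq:add},
\begin{align*}
W_{N+1}-W_N&=\cL\otimes L\otimes\rho_+^*\iota^*\cI'+\cL^2\otimes B^-(\cO_\Delta)\\
&=\cL\otimes L\otimes\rho_-^*\iota^*\cI-\cL^2\otimes B^+(\cO_\Delta).
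\end{align*}
Here $\iota$ acts on the factor $S$, and classes on $S$ are pulled back by the support of $I/I'$. Therefore
\begin{align*}
\Omega_{N+1}&=\Omega_N\cdot c_{\nu+\xi}(\iota^*\cI)\Big(1-\frac C{\nu+2\xi}\Big),\\
\Omega_N&=\Omega_{N+1}\cdot\frac1{c_{\nu+\xi}(\iota^*\cI')}\Big(1+\frac C{\nu+2\xi}\Big).
\end{align*}

\textbf{Step 2: residues.} Consider the rational function
\[\Psi(z)=-\frac{c_{\nu+z}(\iota^*\cI)}{c_{-z}(\cI)}\Big(1-\frac C{\nu+2z}\Big)\]
with coefficients in $H^*(S\times S^{[N]})\otimes\CC(t)$. After expanding in the nilpotent classes, its only finite poles are at $0$, $-t$ and $-t/2$. Let $f$ be a polynomial. Step 1 and \eqref{eq:push} give
\begin{align*}
\rho_{-*}\big(f(\xi)\Omega_{N+1}\big)&=\Omega_N\Res_{z=0}f\Psi,\\
\iota^*\rho_{+*}\big(f(-\nu-\xi)\Omega_{N-1}\big)&=-\Omega_N\Res_{z=-t}f\Psi.
\end{align*}
For the second line we replaced the variable $z$ of \eqref{eq:push} by $z+\nu$. It also holds for $N=0$, with $\Omega_{-1}=0$.

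Since $\iota$ fixes $C$ pointwise, $C\cdot\iota^*\beta=C\cdot\beta$ for every class $\beta$ on $S\times S^{[N]}$. At $z=-\nu/2$ we have $\nu+z=-z$, so
\[\Res_{z=-t/2}f\Psi=\tfrac12C\,f(-\nu/2).\]
At infinity $c_z(\cI)=z+[\mathcal Z]/z+\cdots$, and hence
\[\Psi(z)=1+\frac{\nu-C/2}z+\frac{\iota^*[\mathcal Z]-[\mathcal Z]-C\nu/4}{z^2}+\cdots.\]
The residue theorem for $f=1$ and $f=z$ now yields
\begin{align*}
\rho_{-*}\Omega_{N+1}-\iota^*\rho_{+*}\Omega_{N-1}&=(\nu-C)\,\Omega_N,\\
\rho_{-*}(\xi\,\Omega_{N+1})+\iota^*\rho_{+*}\big((\nu+\xi)\Omega_{N-1}\big)&=(\iota^*[\mathcal Z]-[\mathcal Z])\,\Omega_N.
\end{align*}

\textbf{Step 3: induction.} Multiply the first identity by $x$ and integrate over $S$. This gives $J_1(x)\Omega=0$. Integrating the second identity over $S$ gives $\mathsf D\Omega=0$, where
\[\mathsf D=\q'_{-1}(1)+\q'_1(1)+\q_1(\nu).\]
By \eqref{eq:lehn},
\[[\mathsf D,J_1(x)]=-J_2(x),\qquad[\mathsf D,J_a(x)]=a\big(J_{a-1}(x)-J_{a+1}(x)\big)\quad(a\geq2).\]
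So every $J_a(x)$ kills $\Omega$.
\end{proof}

\subsection{Existence of leaves}

\begin{proposition}\label{prop:nonzero}
Assume that $n\geq4$, and that $n$ is even if $e=0$. On $S^{[N]}$, with $N=n+m$, put
\[\zeta'=G_2(\sigma)^mG_2(\bar\sigma)^mc_n(W_N).\]
Then $G_2(x)\zeta'=0$ and $G_3(x)\zeta'\neq0$ for every non-zero $x\in T$.
\end{proposition}
\begin{proof}
Write $y_a=\q_a(\pt)$ for $a>0$. Let $F$ be a power series in $t$, the $y_a$, and the $\q_a(x')$ with $a>0$ and $x'\in T$. Let $\partial_{a,x}$ be the derivation which sends $\q_a(x')$ to $\langle x,x'\rangle$ and kills the other variables. As $\iota^*x=-x$, the relations $J_a\Omega=0$ give
\begin{align*}
\q_{-a}(\pt)(F\Omega)&=-\big(y_a+(-1)^{a-1}t\big)F\Omega,\\
\q_{-a}(x)(F\Omega)&=\big(\q_a(x)F-a\,\partial_{a,x}F\big)\Omega.
\end{align*}
Put
\[Q(x)=\sum_{a>0}(-1)^{a-1}\q_a(x),\qquad\partial_x=\sum_{a>0}a\,y_a\partial_{a,x},\qquad\eta=\sum_{a>0}(-1)^{a-1}a\,y_a.\]
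Then \eqref{eq:G} gives
\[G_2(x)(F\Omega)=\big(tQ(x)F+\partial_xF\big)\Omega,\qquad\partial_xQ(x')=\langle x,x'\rangle\eta.\]
Since $\langle\bar\sigma,\bar\sigma\rangle=0$, we get $G_2(\bar\sigma)^m\Omega=t^mQ(\bar\sigma)^m\Omega$. By Theorem \ref{thm:gauss}, $\Omega$ contains no negative power of $t$. Writing $\Omega^\circ=\Omega|_{t=0}$, we find
\[G_2(\sigma)^mG_2(\bar\sigma)^m\Omega=m!\,\langle\sigma,\bar\sigma\rangle^m\,t^m\eta^m\Omega^\circ+O(t^{m+1}).\]
The coefficient of $t^m$ in $\Omega_N$ is $c_n(W_N)$. So $\zeta'$ is a non-zero multiple of the weight $N$ part of $\eta^m\Omega^\circ$. As $\partial_x\eta=0$, we have $G_2(x)\zeta'=0$.

Set $y_0=0$ and $y_{-a}=-y_a$. The same relations at $t=0$ give
\[G_3(x)(\eta^m\Omega^\circ)=-\Big(\eta^m\sum_{a>0}\q_a(x)\sum_{i+j=a}y_iy_j\Big)\Omega^\circ.\]
The series in brackets has lowest weight $m+4$, and its part of that weight is
\begin{equation}\label{eq:low}
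y_1^m\big(\q_2(x)y_1^2-2\q_1(x)y_1y_2\big)\neq0.
\end{equation}
Use the basis of $H^*(S,\CC)$ formed by $1,\pt,h,\ell$ and a basis of $T$. The bracket does not involve the variable $\q_1(h)$. If all other variables are set to zero, $\Omega^\circ$ becomes
\[\exp\big(e\,\q_1(h)+\tfrac14\q_1(h)^2\big).\]
By the assumption on $n$, the coefficient of $\q_1(h)^{n-4}$ in this series is positive. The coefficient of $\q_1(h)^{n-4}$ in $G_3(x)\zeta'$ is therefore a non-zero multiple of \eqref{eq:low}.
\end{proof}

\begin{corollary}\label{cor:exist}
Under the same assumptions on $n$, there is a leaf $X\subset M$ with $\alpha(\sigma)|_X\neq0$.
\end{corollary}
\begin{proof}
The Mukai vector $v'=(1,0,1-N)$ of $S^{[N]}$ also satisfies \eqref{eq:gram}. By Witt's theorem for the algebraic part of $\Lambda\otimes\QQ$, there is an isometry $g$ with $g(v)=v'$, $g(w)=w$ and $g|_T=\mathrm{id}$.

Apply Theorem \ref{thm:markman} to the isometry $x\mapsto g(x)^\vee$, and compose with the automorphism $(-1)^j$ of $H^{2j}(S^{[N]})$. We obtain a graded ring isomorphism $\gamma:H^*(M,\CC)\to H^*(S^{[N]},\CC)$ with
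\[(g\otimes\gamma)u(\cE)=u(\cI^\vee),\]
where $\cI^\vee$ is the derived dual.

The $n$-th Chern class of a class of rank $n-1$ does not change when its Chern character is multiplied by the exponential of a class of degree $2$. So \eqref{eq:Bv} shows that $\gamma$ sends $c_n(-B^-(\cE^\vee))$ to $c_n(W_N)$. For $x\in T$, multiplication by $\gamma(\theta(x))$ is $\pm G_2(x)$, and multiplication by $\gamma(\alpha(x))$ is $\pm G_3(x)+\beta\,G_2(x)$ for a class $\beta\in H^2(S^{[N]})$. By Proposition \ref{prop:nonzero},
\[\gamma(\alpha(\sigma)\zeta)=\pm G_3(\sigma)\zeta'\neq0.\]
Since $\zeta$ is a linear combination of classes of leaves, the statement follows.
\end{proof}

\section{Deformations}\label{sec:def}

\subsection{Deforming a leaf}

\begin{lemma}\label{lem:def}
Let $X\subset M$ be a Fano leaf. Let $\mathcal M\to\mathcal B$ be a deformation of $M$ over a smooth germ, with a relative symplectic form. Suppose that the class of this form on every fibre restricts to zero in $H^2(X,\CC)$, under the flat identification of cohomology. Then the relative Douady space is smooth over $\mathcal B$ at $[X]$.
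\end{lemma}
\begin{proof}
Let $A'\to A$ be an extension of Artin local rings with kernel $\CC\epsilon$, and take an $A'$-point of $\mathcal B$. Given a flat deformation $X_A\subset M_A$, we must lift it to $M_{A'}$.

Since $X$ is Fano, $H^2(T_X)=0$, and $X_A$ has an abstract lift $X_{A'}$. On a Stein cover choose lifts $f_i$ of the embedding. Their differences are $\epsilon\tau_{ij}$, for a cocycle $\tau_{ij}$ in $T_M|_X$. The obstruction is the class of this cocycle in $H^1(N_{X/M})$. By \eqref{eq:normal} and $H^1(\cO_X)=0$, it suffices to show that the class of the contractions $\tau_{ij}\lrcorner\,\omega$ vanishes in $H^1(\Omega^1_X)$.

As $H^0(\Omega_X^2)=0$, the relative form $\omega_A$ vanishes on $X_A$. So $f_i^*\omega_{A'}=\epsilon\beta_i$ for closed local $2$-forms $\beta_i$ on $X$. By Cartan's formula, contraction with $\epsilon\tau_{ij}$ is a homotopy between $f_i^*$ and $f_j^*$. These maps and homotopies define a morphism from the relative de Rham complex of $M_{A'}$ to the \v Cech--de Rham complex of $X_{A'}$. Both complexes resolve the constant sheaf $A'$, and the morphism is the identity on constants. It therefore induces the topological restriction $H^2(M,A')\to H^2(X,A')$.

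By hypothesis this restriction kills $[\omega_{A'}]$. So the class of $(\beta_i,\pm\tau_{ij}\lrcorner\,\omega)$ in $\mathbb H^2(\Omega_X^{\geq1})$ maps to zero in $H^2(X,\CC)$. By Hodge degeneration it is zero, and so is its image in $H^1(\Omega_X^1)$.
\end{proof}

Let $\Pi_{e,n}=\ZZ v+\ZZ w$. It is primitive in $\Lambda$, as the coefficients of $h$ and $\ell$ show. By \eqref{eq:gram},
\begin{equation}\label{eq:disc}
\det\Pi_{e,n}=4n+e^2-13.
\end{equation}
For $n\geq4$ it is positive definite. Let $\lambda\in H^2(M,\ZZ)$ generate $\Pi_{e,n}\cap v^\perp$. Then $\lambda^2>0$, and $\lambda^\perp=\Pi_{e,n}^\perp$ has signature $(2,20)$. Let $\mathcal B$ be the locus in the Kuranishi space of $M$ where $\lambda$ stays of type $(1,1)$. By the local Torelli theorem, it is an open subset of the $20$-dimensional period domain of $\Pi_{e,n}^\perp$.

\begin{theorem}\label{thm:family}
Let $e\in\{0,1,2\}$ and $n\geq4$, with $n$ even if $e=0$. After shrinking $\mathcal B$, there is a smooth family of Fano $n$-folds $X_y\subset M_y$, for $y\in\mathcal B$, with $-K_{X_y}=(3-e)H_y$ for an ample line bundle $H_y$. For every $y$, the map $x\mapsto\alpha(x)|_{X_y}$ is an injective morphism of Hodge structures
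\[(\lambda^\perp\otimes\QQ)(-1)\hookrightarrow H^4(X_y,\QQ),\]
where $\lambda^\perp$ is taken in $H^2(M_y,\ZZ)$.
\end{theorem}
\begin{proof}
Take the leaf $X$ of Corollary \ref{cor:exist}. By Proposition \ref{prop:can}, it is Fano and $\lambda^\perp$ restricts to zero on it. The class of the symplectic form of $M_y$ lies in $\lambda^\perp\otimes\CC$, so Lemma \ref{lem:def} gives the family. The formula for the canonical class persists, since the Picard group of a Fano manifold is its torsion-free group $H^2(-,\ZZ)$.

By Lemma \ref{lem:hodge}, the map is a morphism of Hodge structures for every $y$. As a linear map it does not depend on $y$, and it is non-zero by Corollary \ref{cor:exist}. For very general $y$ the Hodge structure $\lambda^\perp\otimes\QQ$ is irreducible. So the map is injective.
\end{proof}

\subsection{Proof of the main results}

\begin{theorem}\label{thm:all}
Let $Y$ and $d$ be as in Theorem \ref{intro:all}. Then $H^2(Y,\QQ)_{\prim}(-1)$ is a sub-Hodge structure of $H^4(X_y,\QQ)$ for some member of the family with $e=1$ and $n=d+3$.
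\end{theorem}
\begin{proof}
The lattice $H^2(Y,\ZZ)$ is the orthogonal complement of a positive vector of $\Lambda$. So $V=H^2(Y,\QQ)_{\prim}$ is the orthogonal complement of a positive definite rational plane $\Pi'$, and $\Pi'\simeq\mathrm{diag}(c,cd)$ for some rational $c>0$. By Witt cancellation,
\[V\simeq\mathbb U^{2}\oplus\mathrm{diag}(-1)^{16}\oplus\Pi'(-1),\]
where $\mathbb U$ is the hyperbolic plane. Scaling by a positive rational number does not change the isometry class of $\mathbb U$. By the four squares theorem, the same holds for $\mathrm{diag}(-1)^4$. Since $\Pi_{1,d+3}\simeq\mathrm{diag}(2,2d)$, the space $V$ is similar to $\Pi_{1,d+3}^\perp\otimes\QQ$, with positive multiplier.

A similarity sends the period of $Y$ to a point of the period domain of $\Pi_{1,d+3}^\perp$. The real special orthogonal group acts transitively on this domain, and its rational points are dense in it. After composing with a rational isometry, we may assume that the point lies in the open set $\mathcal B$. Now apply Theorem \ref{thm:family}.
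\end{proof}

\begin{theorem}\label{thm:four}
Fix a row of \eqref{table} and a value of $d$. The conclusions of Theorem \ref{intro:four} hold on a dense Zariski open subset of the corresponding moduli space of fourfolds.
\end{theorem}
\begin{proof}
Write $H^2(Y,\ZZ)=w'^\perp\subset\Lambda$ with $w'^2=2$. The saturation of the span of $w'$ and the polarization has Gram matrix
\[\begin{pmatrix}2&0\\0&2d\end{pmatrix}\quad\text{or}\quad\begin{pmatrix}2&1\\1&(d+1)/2\end{pmatrix},\]
according as the divisibility is $1$ or $2$. By \eqref{eq:gram} and \eqref{eq:disc}, it is isometric to $\Pi_{e,n}$. A primitive embedding of a lattice of rank two into $\Lambda$ is unique up to isometry; see Chapter 14 in \cite{HuK3}. So $H^2(Y,\ZZ)_{\prim}\simeq\Pi_{e,n}^\perp$ as lattices.

For very general $y\in\mathcal B$ we have $\Pic M_y=\ZZ\lambda$. By the projectivity criterion \cite{Hu}, we may choose the sign of $\lambda$ so that it is ample. Put $(M_y,\lambda)$ in an algebraic family over a smooth irreducible base which dominates its component of the moduli space. By Lemma \ref{lem:def} and openness of smoothness, the relative Hilbert scheme is smooth over this base at $[X_y]$.

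In the component of the Hilbert scheme through $[X_y]$, the smooth Fano subvarieties form a connected open set which dominates the base. The divisibility of the canonical class and the injectivity of $\alpha$ on $\lambda^\perp$ after restriction are preserved by parallel transport. Together with Lemma \ref{lem:hodge}, this gives statements 1 and 3 for a general member of the family.

The period maps of this family and of the moduli space of fourfolds take values in the same arithmetic quotient of the period domain of $\Pi_{e,n}^\perp$. They are algebraic by Borel's theorem, and dominant on each component by the local Torelli theorem. So a general $Y$ has the same period as a general member of the family. This is statement 2.
\end{proof}

\section{Examples}

\begin{example}
The first families given by Theorem \ref{thm:four} are the following.
\[
\begin{array}{c|c|c|c|c}
2d&\text{divisibility}&\dim X&-K_X&\dim M\\ \hline
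2&1&4&2H&12\\
4&1&5&2H&14\\
6&1&6&2H&16\\
6&2&4&3H&8\\
14&2&4&H&18\\
22&2&5&H&20\\
22&2&6&3H&12
\end{array}
\]
In particular, the periods of the general hyper-K\"ahler fourfold of square $4$ are carried by a Fano fivefold. Those of the general fourfold of square $14$ and divisibility $2$ are carried by a Fano fourfold.
\end{example}

\begin{remark}
We end with an expectation, which is neither proved nor used above. The exponential shape of Theorem \ref{thm:gauss} suggests that the degrees of the leaves are given by
\[\sum_n H^n\,\frac{z^n}{n!}=\exp\Big(ez+\frac{z^2}2\Big).\]
For $e=0$ and $n=2,4,6$ this gives $1,3,15$, the degrees of the plane, the cubic fourfold and the Peskine sixfold. For $e=1$ and $n=1,\dots,5$ it gives $1,2,4,10,26$. The first four are the degrees of the line, the quadric surface, the intersection of two quadrics in $\PP^5$ and the Gushel--Mukai fourfold. For $e=2$ and $n=1,\dots,4$ it gives $2,5,14,43$. The first three are the degrees of the conic, the quintic del Pezzo surface and the prime Fano threefold of genus $8$. We expect these classical varieties to be the first members of the three series.
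\end{remark}

\begin{thebibliography}{99}

\bibitem{BFQ} P.~Baum, W.~Fulton, and G.~Quart. Lefschetz--Riemann--Roch and coherent sheaves on singular varieties. \emph{Acta Math.}, 143, 1979.

\bibitem{BLMNPS} A.~Bayer, M.~Lahoz, E.~Macr\`i, H.~Nuer, A.~Perry, and P.~Stellari. Stability conditions in families. \emph{Publ. Math. IH\'ES}, 133, 2021.

\bibitem{BD} A.~Beauville and R.~Donagi. La vari\'et\'e des droites d'une hypersurface cubique de dimension 4. \emph{C. R. Acad. Sci. Paris}, 301, 1985.

\bibitem{CO} E.~Carlsson and A.~Okounkov. Exts and vertex operators. \emph{Duke Math. J.}, 161, 2012.

\bibitem{DK} O.~Debarre and A.~Kuznetsov. Gushel--Mukai varieties: linear spaces and periods. \emph{Kyoto J. Math.}, 59, 2019.

\bibitem{DV} O.~Debarre and C.~Voisin. Hyper-K\"ahler fourfolds and Grassmann geometry. \emph{J. Reine Angew. Math.}, 649, 2010.

\bibitem{FM} E.~Fatighenti and G.~Mongardi. Fano varieties of K3 type and IHS manifolds. arXiv:1904.05679.

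\bibitem{FMOS} L.~Flapan, E.~Macr\`i, K.~G.~O'Grady, and G.~Sacc\`a. The geometry of antisymplectic involutions, II. arXiv:2309.02238.

\bibitem{Hu} D.~Huybrechts. Compact hyperk\"ahler manifolds: basic results. \emph{Invent. Math.}, 135, 1999. Erratum: 152, 2003.

\bibitem{HuK3} D.~Huybrechts. \emph{Lectures on K3 surfaces}. Cambridge University Press, 2016.

\bibitem{HL} D.~Huybrechts and M.~Lehn. \emph{The geometry of moduli spaces of sheaves}. Second edition, Cambridge University Press, 2010.

\bibitem{LP} C.~Lehn and G.~Pacienza. Stability of coisotropic fibrations on holomorphic symplectic manifolds. arXiv:1512.08672.

\bibitem{Le} M.~Lehn. Chern classes of tautological sheaves on Hilbert schemes of points on surfaces. \emph{Invent. Math.}, 136, 1999.

\bibitem{LZ} C.~Li and X.~Zhao. The MMP for deformations of Hilb$^n\,\PP^2$. arXiv preprint, December 2013.

\bibitem{LL} E.~Looijenga and V.~Lunts. A Lie algebra attached to a projective variety. \emph{Invent. Math.}, 129, 1997.

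\bibitem{Ma} E.~Markman. On the monodromy of moduli spaces of sheaves on K3 surfaces. \emph{J. Algebraic Geom.}, 17, 2008.

\bibitem{MN} D.~Maulik and A.~Negu\c t. Lehn's formula in Chow and conjectures of Beauville and Voisin. \emph{J. Inst. Math. Jussieu}, 21, 2022. arXiv:1904.05262.

\bibitem{Mu} S.~Mukai. Non-abelian Brill--Noether theory and Fano 3-folds. arXiv:alg-geom/9704015.

\bibitem{Ne} A.~Negu\c t. Shuffle algebras associated to surfaces. \emph{Selecta Math.}, 25, 2019.

\bibitem{Ne2} A.~Negu\c t. AGT relations for sheaves on surfaces. \emph{Geom. Topol.}, 27, 2023.

\bibitem{NS} T.~A.~Nevins and J.~T.~Stafford. Sklyanin algebras and Hilbert schemes of points. \emph{Adv. Math.}, 210, 2007.

\bibitem{Ob} G.~Oberdieck. Universality of descendent integrals over moduli spaces of stable sheaves on K3 surfaces. \emph{SIGMA}, 18, paper 076, 2022.

\bibitem{OG} K.~G.~O'Grady. The weight-two Hodge structure of moduli spaces of sheaves on a K3 surface. \emph{J. Algebraic Geom.}, 6, 1997.

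\bibitem{PPZ} A.~Perry, L.~Pertusi, and X.~Zhao. Stability conditions and moduli spaces for Kuznetsov components of Gushel--Mukai varieties. \emph{Geom. Topol.}, 26, 2022.

\bibitem{Vo} C.~Voisin. Sur la stabilit\'e des sous-vari\'et\'es lagrangiennes des vari\'et\'es symplectiques holomorphes. In \emph{Complex projective geometry}, London Math. Soc. Lecture Note Ser. 179, 1992.

\bibitem{Yo} K.~Yoshioka. Moduli spaces of stable sheaves on abelian surfaces. \emph{Math. Ann.}, 321, 2001.

\bibitem{Zu} V.~Zuliani. Hodge numbers of a Fano eightfold of K3 type. arXiv:2512.14249.

\end{thebibliography}
\end{document}
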